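\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\let\leq\leqslant
\let\geq\geqslant

\title{$\chi$-boundedness up to a subpolynomial factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every large $n$-vertex graph with bounded clique number and chromatic number at least $n^\eps$ has a triangle-free induced subgraph of large chromatic number.
Thus the conjecture of Galvin and Rödl and of Esperet, which is false in general, holds up to a factor of $n^{o(1)}$.
We also prove that for every forest $T$, the $n$-vertex graphs with clique number $\omega$ and no induced copy of $T$ have chromatic number at most $2^{(\log\omega)^{O(1)}}n^{o(1)}$.
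This is a quasi-polynomial form of the Gyárfás--Sumner conjecture, again up to a factor of $n^{o(1)}$.
\end{abstract}

\section{Introduction}

For a class of graphs $\calC$, let $\chi_\calC(k)$ be the supremum of the chromatic numbers $\chi(G)$ over the graphs $G\in\calC$ with clique number $\omega(G)=k$.
The class is \emph{$\chi$-bounded} if all these values are finite, and \emph{hereditary} if it contains the induced subgraphs of its members.
A graph is \emph{$H$-free} if none of its induced subgraphs is isomorphic to $H$.
We write $\log$ for the binary logarithm.

Two conjectures once promised a simple description of hereditary $\chi$-bounded classes.
The first, due to Galvin and Rödl and independently to Esperet (see~\cite{GIPSSTT,SS}), was that such a class can be recognised from its triangle-free members, that is, that $\chi_\calC(2)<\infty$ implies $\chi$-boundedness.
The second, due to Esperet~\cite{Esperet}, was that $\chi_\calC$ then grows at most polynomially.
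Carbonero, Hompe, Moore, and Spirkl~\cite{CHMS} refuted the first with $K_4$-free graphs of unbounded chromatic number whose triangle-free induced subgraphs are $4$-colourable.
Briański, Davies, and Walczak~\cite{BDW} refuted the second.
They showed that, even with $\chi_\calC(2)$ fixed, the other values of $\chi_\calC$ can be arbitrarily large.
Girão et al.~\cite{GIPSSTT} extended these constructions from cliques to arbitrary excluded graphs.

We show that the first conjecture is nevertheless true whenever the chromatic number is polynomial in the number of vertices.

\begin{theorem}\label{thm:main}
For all positive integers $c$ and $\omega$ and every $\eps>0$, there is $n_0$ with the following property.
Every graph with $n\geq n_0$ vertices, clique number at most $\omega$, and chromatic number at least $n^\eps$ has a triangle-free induced subgraph with chromatic number greater than $c$.
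\end{theorem}

By~\cite{CHMS}, the threshold $n^\eps$ cannot be replaced by a constant.
In terms of classes, Theorem~\ref{thm:main} reads as follows.

\begin{corollary}\label{cor:main}
For every positive integer $c$ and every $\eps>0$, there is a function $f$ such that if $\calC$ is hereditary and $\chi_\calC(2)\leq c$, then $\chi(G)\leq f(\omega(G))\,n^\eps$ for every $n$-vertex graph $G\in\calC$.
\end{corollary}

The function $f$ does not depend on the class.
So the freedom found in~\cite{BDW} disappears once a factor of $n^\eps$ is allowed, however the graphs are constructed.
It is conjectured in~\cite{BDW} that a hereditary class is $\chi$-bounded if, for some $k\geq 2$, its members with clique number at most $k$ are $k$-colourable.
Corollary~\ref{cor:main} proves this up to a factor of $n^{o(1)}$, under a much weaker assumption.

Our second result concerns the dependence on the clique number.
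Gyárfás~\cite{Gyarfas} and Sumner~\cite{Sumner} conjectured that the $T$-free graphs are $\chi$-bounded for every forest $T$, and these classes are the central test for what survives of Esperet's conjecture.
Nguyen~\cite{Nguyen} proved a polynomial bound when $T$ is the five-vertex path.
For general forests, the closest result we know is that of Nguyen, Scott, and Seymour~\cite{NSS}: a $T$-free graph on $n$ vertices has a stable set of size $n^{1-\eps}$ provided that its clique number is at most a small constant times $\log\log n$.
We extend this range to $2^{(\log n)^{\Omega(1)}}$.

\begin{theorem}\label{thm:forest}
For every forest $T$, there are $C,\delta>0$ such that every $T$-free graph $G$ with $n$ vertices and clique number $\omega\geq 2$ satisfies
\[
\log\chi(G)\leq C(\log n\cdot\log\omega)^{1-\delta}.
\]
In particular, $\chi(G)\leq\max\bigl\{2^{(\log\omega)^{2/\delta}},\ 2^{C(\log n)^{1-\delta/2}}\bigr\}$.
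\end{theorem}

The second assertion follows from the first if $\log\omega\leq(\log n)^{\delta/2}$, and from $\chi(G)\leq n$ otherwise.

We obtain Theorem~\ref{thm:main} from a local statement in which the clique number plays no role.
Here $\alpha(G)$ is the maximum size of a stable set in $G$.

\begin{theorem}\label{thm:local}
For every positive integer $c$ and every $\eps\in(0,1)$, there are $\beta>0$ and $n_0$ with the following property.
Let $G$ have $n\geq n_0$ vertices and $\alpha(G)\leq n^{1-\eps}$, and suppose that the neighbourhood of every vertex has chromatic number at most $n^\beta$.
Then $G$ has a triangle-free induced subgraph with chromatic number greater than $c$.
\end{theorem}

Both proofs build stable layers by random sampling.
For Theorem~\ref{thm:local}, the layers play the role that they have in the constructions of Tutte~\cite{Descartes} and Zykov~\cite{Zykov}.
Several ingredients have precedents.
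Keeping a random stable subset of the neighbourhood of each sampled vertex goes back to Johansson~\cite{Johansson}.
Union bounds over much smaller layers appear in~\cite{PRS,JSS}, and passing repeatedly to subsets of much smaller degree appears in~\cite{NSS}.
The proof of Lemma~\ref{lem:controlled} finds an almost complete pair by an argument in the style of~\cite{EH,FS}, and uses it to halve the clique number, as complete pairs are used in~\cite{SSS}.

For subgraphs that need not be induced, Rödl~\cite{Rodl} proved that huge chromatic number always forces a triangle-free subgraph of large chromatic number.
The corresponding statement for larger girth was recently disproved (see~\cite{NW}), and Li~\cite{Li} studied it under a polynomial sparsity assumption.
For background on $\chi$-boundedness, see~\cite{SS}.

\section{Proofs}

For a set $X$ of vertices of a graph $G$, we write $\alpha(X)$, $\omega(X)$, $\chi(X)$, $\Delta(X)$, and $e(X)$ for the stability number, clique number, chromatic number, maximum degree, and number of edges of $G[X]$.
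The open and closed neighbourhoods of $v$ are $N(v)$ and $N[v]$.
The \emph{Hall ratio} $\rho(X)$ is the maximum of $|Y|/\alpha(Y)$ over nonempty $Y\subseteq X$, with $\rho(\emptyset)=0$.
If $G$ has $n\geq 2$ vertices, then
\begin{equation}\label{eq:basic}
\rho(X\cup Y)\leq\rho(X)+\rho(Y),\qquad \Delta(X)\geq\rho(X)-1,\qquad \chi(X)\leq 2\rho(X)\log n.
\end{equation}
The last inequality follows by repeatedly removing a largest stable set.

We start by deducing the first two results from Theorem~\ref{thm:local}.

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main} assuming Theorem~\ref{thm:local}]
Fix $c$, and consider only graphs whose triangle-free induced subgraphs are $c$-colourable.
We show by induction on $\omega$ that for every $\eps>0$, those with $n$ vertices and clique number at most $\omega$ have chromatic number $O_{c,\omega,\eps}(n^\eps)$.
This is Corollary~\ref{cor:main}, and applied with $\eps/2$ it gives Theorem~\ref{thm:main}.

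The case $\omega=1$ is trivial.
Let $\omega\geq 2$ and $\eps<1$, and take $\beta$ from Theorem~\ref{thm:local} for $c$ and $\eps/2$.
Let $Y$ be a set of $m$ vertices in one of our graphs $G$.
By the induction hypothesis, all neighbourhoods in $G[Y]$ have chromatic number $O(m^{\beta/2})$, which is at most $m^\beta$ for large $m$.
Theorem~\ref{thm:local} then gives $\alpha(Y)>m^{1-\eps/2}$ for large $m$.
Hence $\rho(V(G))=O(n^{\eps/2})$, and \eqref{eq:basic} completes the induction.
\end{proof}

The next lemma is used for both Theorem~\ref{thm:local} and Theorem~\ref{thm:forest}.
Let $R$ and $W$ be disjoint sets of vertices.
We call $R$ a \emph{layer over} $W$ if $R$ is stable, every vertex of $W$ has exactly one neighbour in $R$ (its \emph{parent}), and $N(t)\cap W$ is stable for every $t\in R$.

\begin{lemma}\label{lem:sample}
Let $L$ be an integer with $1\leq L\leq D$, let $0<\kappa\leq 1$, and let $0<\eta\leq\kappa/128$.
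Let $X$ be a set of vertices with $\Delta(X)\leq D$ and $\chi(N(v)\cap X)\leq L$ for all $v\in X$.
Let $\calU$ be a nonempty family of subsets of $X$ such that $2e(U)\geq\kappa D|X|$ for all $U\in\calU$, and
\[
\ln(4|\calU|)\leq\frac{\kappa\eta|X|}{64D}.
\]
Then there are $R,W\subseteq X$ such that $R$ is a layer over $W$ and the following hold:
\begin{enumerate}
\item[\textup{(i)}] $|R|\leq\eta|X|/D$, \ $|W|\leq 2\eta|X|/L$, and $\Delta(W)\leq 16\eta D/(\kappa L)$;
\item[\textup{(ii)}] for every $U\in\calU$, at least $\kappa\eta|X|/(16L)$ vertices of $W\cap U$ have their parent in $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
For every $v\in X$, partition $N(v)\cap X$ into exactly $2L$ stable sets, possibly empty, each of size at most $\lceil D/L\rceil\leq 2D/L$.
Such a partition is obtained by splitting the classes of an $L$-colouring.
Put $s=\lfloor\eta|X|/D\rfloor$ and $m=s\kappa D/(2L)$.
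Our assumptions give $\eta|X|/D\geq 1$, so $s\geq\eta|X|/(2D)$.
Independently for $i=1,\ldots,s$, choose $t_i\in X$ uniformly, and let $X_i$ be a uniformly chosen part of $N(t_i)\cap X$.
An \emph{incidence} is a pair $(i,u)$ with $u\in X_i$.
Each of the following three events has probability at most $1/4$.

The first event is that for some $U\in\calU$, fewer than $m/2$ incidences $(i,u)$ satisfy $t_i,u\in U$.
For fixed $U$, the number of these incidences is a sum of $s$ independent variables with values in $[0,2D/L]$, and its mean is $s\cdot 2e(U)/(2L|X|)\geq m$.
By the Chernoff bound, it is less than $m/2$ with probability at most $\exp(-s\kappa/32)\leq 1/(4|\calU|)$.

Call an incidence $(i,u)$ \emph{bad} if $t_j\in N[t_i]\cup N[u]$ for some $j\neq i$.
The second event is that more than $m/8$ incidences are bad.
The expected number of incidences is at most $sD/(2L)=m/\kappa$.
Given $t_i$ and $X_i$, an incidence $(i,u)$ is bad with probability at most $2s(D+1)/|X|\leq 4\eta$.
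So the expected number of bad incidences is at most $m/32$, and Markov's inequality applies.

The third event is that more than $2m\eta D/(\kappa L)$ ordered pairs of incidences $(i,u),(j,v)$ have $u$ adjacent to $v$.
Such a pair has $i\neq j$, because $X_i$ is stable.
A given vertex lies in $X_i$ with probability at most $D/(2L|X|)$.
Hence the expected number of these pairs is at most
\[
s^2\cdot D|X|\cdot\Bigl(\frac{D}{2L|X|}\Bigr)^2\leq\frac{m\eta D}{2\kappa L},
\]
and Markov's inequality applies again.

Fix an outcome in which none of the three events occurs.
Let $R$ consist of the vertices $t_i$ such that $t_j\notin N[t_i]$ for all $j\neq i$.
Let $W_0$ consist of the vertices $u$ that occur in an incidence $(i,u)$ that is not bad.
For such an incidence, $u\notin R$, the index $i$ is determined by $u$, and $t_i$ is the unique neighbour of $u$ in $R$.
In particular $N(t_i)\cap W_0\subseteq X_i$, so $R$ is a layer over $W_0$.
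Obtain $W$ by deleting the vertices of degree greater than $16\eta D/(\kappa L)$ in $G[W_0]$, of which there are at most $m/8$.
Then (i) holds.
The number of vertices counted in (ii) is at least $m/2-m/8-m/8\geq\kappa\eta|X|/(16L)$.
\end{proof}

We now stack layers.
A \emph{$j$-system} is a sequence $\Sigma=(R_1,\ldots,R_j,W)$ of disjoint sets of vertices in which every $R_i$ is a layer over $R_{i+1}\cup\cdots\cup R_j\cup W$.
Its \emph{base} is $R_1\cup\cdots\cup R_j$ and its \emph{top} is $W$.
The base is triangle-free: a triangle would have exactly one vertex $t$ in the first layer that it meets, and the neighbours of $t$ in later layers form a stable set.

By a \emph{$q$-labelling} we mean an arbitrary map from the base to $\{1,\ldots,q\}$.
Given a $q$-labelling and a \emph{pattern} $a\in\{1,\ldots,q\}^j$, we define a $j$-system $\Sigma^a=(R_1^a,\ldots,R_j^a,W^a)$ recursively.
The set $R_i^a$ consists of the vertices of $R_i$ that have label $a_i$ and whose parent in $R_h$ belongs to $R_h^a$ for every $h<i$.
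The set $W^a$ consists of the vertices of $W$ whose parent in $R_h$ belongs to $R_h^a$ for every $h\leq j$.
We say that $\Sigma$ is \emph{$(q,m)$-robust} if for every $q$-labelling, some pattern $a$ has $|W^a|\geq m$.

Robustness forces large chromatic number.
Indeed, suppose that the labelling is a proper colouring and $W^a\neq\emptyset$.
Then every $R_i^a$ is nonempty, and for $h<i$, each vertex of $R_i^a$ has a neighbour in $R_h^a$.
So $a_1,\ldots,a_j$ are distinct.
Consequently,
\begin{equation}\label{eq:goal}
\text{the base of a $(c,m)$-robust $(c+1)$-system with $m>0$ is not $c$-colourable.}
\end{equation}

When we add a layer, we need it to have many edges inside some set $W^a$ for every labelling of the previous layers.
A labelling for which all the sets $W^a$ are sparse prevents this.
In that case we will move to one of the systems $\Sigma^a$, using the following lemma.

\begin{lemma}\label{lem:split}
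Let $\Sigma$ be a $(q\,p^{q^j},m)$-robust $j$-system.
For every $q$-labelling $\phi$ of its base, there is a pattern $a$ such that $\Sigma^a$ is $(p,m)$-robust.
\end{lemma}

\begin{proof}
Suppose not.
For each of the $q^j$ patterns $a$, choose a $p$-labelling $\psi_a$ showing that $\Sigma^a$ is not $(p,m)$-robust, and extend it arbitrarily to the base of $\Sigma$.
Label each vertex $v$ of the base by $(\phi(v),(\psi_a(v))_a)$.
For this labelling, some pattern $A$ has $|W^A|\geq m$.
Let $a$ be the sequence of $\phi$-coordinates of $A$, and let $b$ be its sequence of $\psi_a$-coordinates.
By induction on $i$, the $i$th layer of $\Sigma^A$ is contained in the $i$th layer of $(\Sigma^a)^b$.
Thus $W^A$ is contained in the top of $(\Sigma^a)^b$, contrary to the choice of $\psi_a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Put
\[
g=7(c+1)^2,\qquad \beta=\frac{\eps}{(c+2)g},\qquad \lambda=n^\beta,\qquad L=\lfloor\lambda\rfloor.
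\]
Define $g_0=g$ and $g_{j+1}=g_j-9j-7$.
Then $g_{c+1}\geq 0$, so $9j+7\leq g_j\leq g$ for $0\leq j\leq c$.

We prove the following by induction on $j\in\{0,\ldots,c+1\}$.
For every positive integer $q$, if $n$ is large enough in terms of $c$, $\eps$, and $q$, then there are a $j$-system $\Sigma$, with base $B$ and top $W$, and positive reals $M$ and $D$ such that
\begin{enumerate}
\item[(a)] $|W|\leq M$, \ $\Delta(W)\leq D\leq n$, and $M\geq n\lambda^{-jg}$;
\item[(b)] $\Sigma$ is $(q,M\lambda^{-3j})$-robust;
\item[(c)] $M/D\geq\lambda^{g_j}(|B|+1)$.
\end{enumerate}
The case $j=c+1$, $q=c$ proves the theorem, by \eqref{eq:goal}.

For $j=0$, take $W=V(G)$, $M=n$, and $D=\Delta(G)$.
The assumption on neighbourhoods gives $D\leq\lambda\alpha(G)$, so $M/D\geq n^\eps/\lambda\geq\lambda^g$.

Now let $j\leq c$, and let $q$ be the value for which we want a $(j+1)$-system.
Put $r=\lceil 1/\beta\rceil+1$, and define $q_r=1$ and $q_k=q\,q_{k+1}^{q^j}$ for $0\leq k<r$.
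Take $\Sigma,B,M,D$ from the induction hypothesis applied with $q_0$, and put
\[
m=M\lambda^{-3j},\qquad \kappa=\lambda^{-3j-2},\qquad \eta=\lambda^{6j+4-g_j}.
\]
Choose $k\in\{0,\ldots,r\}$ maximum such that there is a $(q_k,2^{-k}m)$-robust $j$-system $\Sigma'$ whose base has at most $|B|$ vertices and whose top $X$ satisfies $|X|\leq M$ and $\Delta(X)\leq D\lambda^{-k}$.
The system $\Sigma$ shows that $k$ exists.
Write $D'=D\lambda^{-k}$.
For large $n$,
\begin{equation}\label{eq:size}
|X|\geq 2^{-k}m\geq M\lambda^{-3j-1}\geq n\lambda^{-cg-3c-1}\geq\lambda^2\alpha(G).
\end{equation}
Hence $D'\geq\Delta(X)\geq\lambda^2-1\geq L\geq 1$.
Since $D\leq n=\lambda^{1/\beta}$, it follows that $k<r$.

We claim that every $q$-labelling of the base of $\Sigma'$ has a pattern $a$ with
\begin{equation}\label{eq:dense}
2e(X^a)\geq\kappa MD'.
\end{equation}
Suppose that this fails for some labelling.
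By Lemma~\ref{lem:split}, some $(\Sigma')^a$ is $(q_{k+1},2^{-k}m)$-robust.
The number of vertices of degree greater than $D'/\lambda$ in $G[X^a]$ is at most $\kappa\lambda M=m/\lambda\leq 2^{-k-1}m$.
Deleting them from the top leaves a $(q_{k+1},2^{-k-1}m)$-robust system, which contradicts the maximality of $k$.
This proves the claim.

For each $q$-labelling, choose one set $X^a$ satisfying \eqref{eq:dense}, and let $\calU$ be the family of the chosen sets.
Then $|\calU|\leq q^{|B|}$.
By (c) and \eqref{eq:size},
\begin{equation}\label{eq:room}
\eta|X|/D'\geq\lambda^{3j+3}(|B|+1).
\end{equation}
For large $n$, we therefore have $\kappa\eta|X|/D'\geq\lambda(|B|+1)\geq 64\ln(4|\calU|)$.
Also $\eta/\kappa=\lambda^{9j+6-g_j}\leq 1/\lambda\leq 1/128$.
So Lemma~\ref{lem:sample} applies to $X$ with maximum degree bound $D'$, and gives a layer $R$ over a set $W^+$.
Appending $R$ to the layers of $\Sigma'$ gives a $(j+1)$-system with top $W^+$ and base $B^+$, say.
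We check (a)--(c) for
\[
M^+=\frac{2\eta|X|}{L},\qquad D^+=\frac{16\eta D'}{\kappa L}.
\]

Lemma~\ref{lem:sample}(i) gives $|W^+|\leq M^+$ and $\Delta(W^+)\leq D^+\leq D'\leq n$.
By \eqref{eq:size}, $M^+\geq M\lambda^{3j+2-g_j}\geq M\lambda^{-g}$.
Thus (a) holds.

Consider a $q$-labelling of $B^+$, and let $U=X^a$ be the set chosen for its restriction to the base of $\Sigma'$.
By Lemma~\ref{lem:sample}(ii), at least $\kappa M^+/32$ vertices of $W^+\cap U$ have their parent in $R\cap U$.
For at least a $1/q$ fraction of them, this parent has the same label $b$.
These vertices all belong to $(W^+)^{(a,b)}$, and there are at least $\kappa M^+/(32q)\geq M^+\lambda^{-3j-3}$ of them.
Thus (b) holds.

Finally, \eqref{eq:room} and Lemma~\ref{lem:sample}(i) give $|B^+|+1\leq 2\eta|X|/D'$.
Therefore
\[
\frac{M^+}{D^+}=\frac{\kappa|X|}{8D'}\geq\frac{\kappa}{16\eta}(|B^+|+1)\geq\lambda^{g_j-9j-7}(|B^+|+1),
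\]
which is (c).
\end{proof}

It remains to prove Theorem~\ref{thm:forest}.
Call a set $X$ of vertices \emph{$K$-controlled} if every $Y\subseteq X$ with $\rho(Y)>K$ contains a vertex $v$ with $\rho(N(v)\cap Y)\geq\rho(Y)/K$.
We first bound the Hall ratio of controlled sets.
This works for any excluded graph.

\begin{lemma}\label{lem:controlled}
For every graph $H$ with at least two vertices, there is $C$ with the following property.
Let $G$ be an $H$-free graph with $n$ vertices and clique number $\omega\geq 2$, and let $K\geq\omega$.
Then every nonempty $K$-controlled set $X$ satisfies
\[
\log\rho(X)\leq C\sqrt{\log n\cdot\log\omega\cdot\log K}.
\]
\end{lemma}

\begin{proof}
Put $h=|V(H)|$ and $\eps=\sqrt{\log\omega\cdot\log K/\log n}$.
If $\eps\geq 1$, then the assertion follows from $\rho(X)\leq n$, so assume that $\eps<1$.
For nonempty $Y\subseteq X$, let $\Phi(Y)$ be the maximum of $|Z|^{1-\eps}/\alpha(Z)$ over nonempty $Z\subseteq Y$.
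Put
\[
\kappa=(2K)^{-h^2/\eps},\qquad \delta=\frac{1}{8\omega},\qquad x=\frac{\kappa}{2}\Bigl(\frac{\delta}{2}\Bigr)^{h^2}.
\]

We claim that every $Y\subseteq X$ with $\Phi(Y)\geq 2\omega/x$ has a nonempty subset $Y'$ with $\Phi(Y')\geq x\Phi(Y)$ and $\omega(Y')\leq\omega(Y)/2$.
This suffices.
The clique number cannot be halved $\lfloor\log\omega\rfloor+1$ times, so the claim gives $\Phi(X)\leq 2\omega x^{-\log\omega-1}$.
Since $\log(1/x)=O_h(\eps^{-1}\log K)$, we get
\[
\log\rho(X)\leq\eps\log n+\log\Phi(X)\leq\eps\log n+O_h(\eps^{-1}\log\omega\cdot\log K),
\]
which is the required bound.

To prove the claim, let $Z\subseteq Y$ attain $\Phi=\Phi(Y)$.
Put $r=|Z|/\alpha(Z)=\Phi|Z|^\eps$, and note that $r>(2K)^h$.
Every $S\subseteq Z$ satisfies $\rho(S)\leq\Phi|S|^\eps$.
Hence
\begin{equation}\label{eq:large}
\rho(S)\geq r(2K)^{-h}\quad\text{implies}\quad |S|\geq(2K)^{-h/\eps}|Z|.
\end{equation}

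First we find many cliques in $Z$.
Suppose that $Z'\subseteq Z$ and $\rho(Z')\geq r(2K)^{-i}$, where $0\leq i<h$.
Let $S$ be the set of vertices $v\in Z'$ with $\rho(N(v)\cap Z')\geq\rho(Z')/(2K)$.
Since $\rho(Z')/2>K$ and $X$ is $K$-controlled, we have $\rho(Z'\setminus S)<\rho(Z')/2$.
So $\rho(S)\geq\rho(Z')/2$, and \eqref{eq:large} applies to $S$.
Starting with $Z'=Z$, we may thus choose $h$ vertices one after another, each time picking $v\in S$ and replacing $Z'$ by $N(v)\cap Z'$.
This produces at least $\kappa|Z|^h$ ordered cliques of size $h$.

Next we find an almost complete pair.
Let $H_0,\ldots,H_p$ be graphs on $V(H)$ such that $H_0$ is complete, $H_p=H$, and each is obtained from the previous one by deleting an edge.
Put $\kappa_i=\kappa(\delta/2)^i$.
Choose $i$ maximum such that $G[Z]$ has at least $\kappa_i|Z|^h$ labelled induced copies of $H_i$.
Since $G$ is $H$-free, $i<p$.
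Let $yz$ be the edge of $H_i$ that is missing from $H_{i+1}$.

For each labelled induced copy of $H_i-\{y,z\}$ in $G[Z]$, let $A$ be the set of vertices of $Z$ that extend it to a copy of $H_i-z$, and let $B$ be the set of those that extend it to a copy of $H_i-y$.
The products $|A||B|$ sum to at least $\kappa_i|Z|^h$.
The terms with $\min\{|A|,|B|\}<\kappa_i|Z|/2$ contribute at most $\kappa_i|Z|^h/2$.
Every pair of distinct nonadjacent vertices in $A\times B$ gives a copy of $H_{i+1}$.
By the maximality of $i$, there are therefore sets $A,B\subseteq Z$, each of size at least $\kappa_i|Z|/2\geq 2x|Z|$, with fewer than $\delta|A||B|$ such pairs.

Let $A'$ consist of the vertices of $A$ that are distinct from and nonadjacent to at most $2\delta|B|$ vertices of $B$.
Then $|A'|\geq|A|/2\geq x|Z|$.
Let $Q$ be a largest clique in $A'$, and let $B'$ consist of the vertices of $B\setminus Q$ adjacent to every vertex of $Q$.
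Since $|B|\geq 2x|Z|\geq 2x\Phi\geq 4\omega$, we have
\[
|B'|\geq|B|-2\delta\omega|B|-\omega\geq|B|/2\geq x|Z|.
\]
Moreover, $\omega(A')+\omega(B')\leq\omega(Y)$.
So one of $A'$ and $B'$, call it $Y'$, has clique number at most $\omega(Y)/2$.
It satisfies $\Phi(Y')\geq(x|Z|)^{1-\eps}/\alpha(Z)\geq x\Phi$, as claimed.
\end{proof}

In a set that is not controlled, Lemma~\ref{lem:sample} yields a layer over a set that still has large Hall ratio.
We use this to grow a tree by one level.
For a positive integer $b$, let $T_0$ be a single root vertex, and obtain $T_{j+1}$ by joining a new root to the roots of $b$ disjoint copies of $T_j$.
Every forest is an induced subgraph of some $T_d$, for suitable $b$ and $d\geq 1$.

To keep the tree induced, we have to remember some sets that it must avoid.
A \emph{restriction of order $r$} on a set $X$ consists of a family $\calS$ of stable sets of $G$, with every vertex in at most $r$ of them, and for each $u\in X$ a subfamily $\calS(u)\subseteq\calS$ with at most $r$ members.
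A copy of $T_j$ in $X$ with root $u$ \emph{respects} the restriction if none of its vertices other than $u$ lies in a member of $\calS(u)$.

\begin{lemma}\label{lem:tree}
Fix $b,d\geq 1$.
For all integers $j,r\geq 0$, there is $C_{j,r}\geq 1$ with the following property.
Let $G$ be a $T_d$-free graph with $n$ vertices and clique number $\omega\geq 2$, and put $P=\log n\cdot\log\omega$.
If $X\subseteq V(G)$ is nonempty and
\[
\log\rho(X)>C_{j,r}P^{1-2^{-j-1}},
\]
then every restriction of order $r$ on $X$ is respected by some induced copy of $T_j$ in $X$.
\end{lemma}

\begin{proof}
We use induction on $j$, the case $j=0$ being trivial.
Assume the statement for $j$ and all $r$, and consider $T_{j+1}$ and a restriction of order $r$ on $X$.
Define $\sigma$ by $\log\sigma=C_{j,r+1}P^{1-2^{-j-1}}$, and put
\[
\tau=|V(T_{j+1})|,\qquad \ell=2\log n,\qquad \kappa=\frac{1}{2\ell},\qquad \eta=\frac{\kappa^2}{1024\tau},\qquad K=\frac{256\,\omega\sigma\ell}{\kappa\eta}.
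\]
Both $\log\omega$ and $\log\ell$ are $O(\sqrt P)$.
So $\log K=O(P^{1-2^{-j-1}})$, where the implicit constants depend only on $b,d,j,r$.

We first find $X'\subseteq X$ with $\rho(X')\geq 4^{-r}\rho(X)$ such that no $u\in X'$ has a neighbour in $X'$ that lies in a member of $\calS(u)$.
Mark each member of $\calS$ independently with probability $1/2$.
Put $u\in X$ into $X'$ if every member of $\calS$ containing $u$ is marked and every member of $\calS(u)$ not containing $u$ is unmarked.
Suppose that $u\in X'$ has a neighbour $v\in S\in\calS(u)$.
As $S$ is stable, $u\notin S$, so $S$ is unmarked and $v\notin X'$.
Each vertex of $X$ is kept with probability at least $4^{-r}$.
Some outcome therefore keeps a $4^{-r}$ fraction of a set attaining $\rho(X)$, as required.

We have $\sqrt{P\log K}=O(P^{1-2^{-j-2}})$.
So if $C_{j+1,r}$ is large enough, then Lemma~\ref{lem:controlled} shows that $X'$ is not $K$-controlled.
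Thus there is $Y\subseteq X'$ with $\rho_0:=\rho(Y)>K$ and $\rho(N(v)\cap Y)<\rho_0/K$ for all $v\in Y$.
By passing to a subset, we may assume that $|Y|=\rho_0\,\alpha(Y)$.
Then $\Delta(Y)\leq|Y|/K$.
By \eqref{eq:basic}, all neighbourhoods in $G[Y]$ have chromatic number at most $L:=\lfloor\ell\rho_0/K\rfloor$, and $L\geq 1$.

Starting from $Y$, delete a vertex of maximum degree $\lceil|Y|/2\rceil$ times.
Before each deletion, more than $|Y|/2\geq\alpha(Y)$ vertices remain.
So the degrees of the deleted vertices form a nonincreasing sequence in $[1,n)$.
At least $|Y|/(2\ell)$ consecutive terms lie in one interval $[2^i,2^{i+1})$.
Let $Z$ be the set that remains just before the first of these deletions, and put $D=\Delta(Z)$.
Then
\[
|Z|\geq|Y|/2,\qquad 2e(Z)\geq\kappa D|Z|,\qquad |Z|/D\geq K/2,\qquad D\geq\rho_0/2-1\geq L.
\]
Hence Lemma~\ref{lem:sample} applies to $Z$ with $\calU=\{Z\}$.
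It gives a layer $R$ over a set $W$ such that
\begin{equation}\label{eq:pack}
|W|\geq w:=\frac{\kappa\eta|Z|}{16L}\geq 8\sigma\alpha(Y),\qquad
|R|\,\Delta(W)\leq\frac{16\eta^2|Z|}{\kappa L}=\frac{w}{4\tau}.
\end{equation}
In particular, $W$ is not stable, so $\Delta(W)\geq 1$.

Define a restriction of order $r+1$ on $W$ as follows.
Add to $\calS$ the stable sets $N(t)\cap W$ for $t\in R$, which are pairwise disjoint.
To a vertex of $W$ with parent $t$, assign the subfamily $\calS(t)\cup\{N(t)\cap W\}$.
Take a maximal collection of disjoint induced copies of $T_j$ in $W$ such that each respects the new restriction, no edge joins two of them, and no $t\in R$ is the parent of more than $b$ of their roots.

Suppose that every $t\in R$ is the parent of fewer than $b$ roots.
Then the copies have at most $\tau|R|$ vertices in total.
By \eqref{eq:pack}, their closed neighbourhoods cover at most $2\tau|R|\Delta(W)\leq w/2$ vertices of $W$.
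The rest of $W$ has Hall ratio at least $w/(2\alpha(Y))>\sigma$.
By the induction hypothesis, it contains a further copy respecting the new restriction, contrary to maximality.

So some $t\in R$ is the parent of $b$ roots.
The other vertices of these $b$ copies avoid $N(t)$, so together with $t$ the copies induce $T_{j+1}$.
Those other vertices also avoid the members of $\calS(t)$.
The $b$ roots avoid them too, because they are neighbours of $t$ in $X'$.
Thus this copy of $T_{j+1}$ respects the original restriction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forest}]
Choose $b$ and $d$ so that $T$ is an induced subgraph of $T_d$, and put $\delta=2^{-d-1}$.
Every $T$-free graph $G$ is $T_d$-free.
Lemma~\ref{lem:tree}, with $j=d$ and the empty restriction, gives $\log\rho(V(G))\leq C_{d,0}(\log n\cdot\log\omega)^{1-\delta}$.
By \eqref{eq:basic}, $\log\chi(G)$ exceeds $\log\rho(V(G))$ by at most $1+\log\log n$, which is absorbed by increasing the constant.
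\end{proof}

\section{Concluding remarks}

Our results are approximate in that they allow a factor depending on $n$.
Such a factor is necessary in Corollary~\ref{cor:main}.
We have not removed it in the setting of Theorem~\ref{thm:forest} or in that of the conjecture from~\cite{BDW}, so we settle neither that conjecture nor the Gyárfás--Sumner conjecture.

The bound on $n_0$ in Theorem~\ref{thm:main} is poor, because the number of labels grows doubly exponentially with each layer.
It would be interesting to determine how large the chromatic number of an $n$-vertex $K_4$-free graph can be when its triangle-free induced subgraphs have bounded chromatic number.

The same loss stops us from getting a good dependence on the clique number in Corollary~\ref{cor:main}.
Lemma~\ref{lem:controlled} holds in every proper hereditary class.
What is missing is a version of Lemma~\ref{lem:tree} that produces a triangle-free graph of large chromatic number in place of a tree.
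This would give a positive answer to the following question, and with it a weak form of Esperet's conjecture for all hereditary $\chi$-bounded classes.

\begin{question}
Let $\calC$ be a hereditary class with $\chi_\calC(2)<\infty$.
Is there $d$ such that every graph in $\calC$ with $n$ vertices and clique number $\omega$ has chromatic number at most $2^{(\log\omega)^d}n^{o(1)}$?
\end{question}

\end{document}
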